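\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{dfn}{Definition}
\newtheorem*{que}{Question}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\eps}{\varepsilon}

\title{Nonnegative curvature and the elliptic genus without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first $n^{1/8-\eps}$ coefficients of the elliptic genus vanish on a closed Spin manifold of large dimension $n$ with nonnegative sectional curvature and pinched Ricci curvature. No symmetry is assumed, and the conclusion holds for the $\hat A$--genus twisted by any tensor bundle of degree at most $n^{1/8-\eps}$. The proof combines a short Ricci flow, a Hardy inequality for the curvature operator and an estimate in the Clifford algebra.
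\end{abstract}

\maketitle

\section{Introduction}

What does sectional curvature know about a manifold that Ricci curvature does not? For closed, simply-connected manifolds there is one classical answer, Gromov's bound on the Betti numbers \cite{Gro81}. Index theory is a natural place to look for another.

By the theorem of Lichnerowicz \cite{Lic63}, the $\hat A$--genus of a Spin manifold of positive scalar curvature is zero. Positive Ricci curvature imposes no further condition on the rational Spin bordism class \cite{HH26}. On the other hand, the $\hat A$--genus is only the first coefficient of the elliptic genus
$$ \phi_0(M^{n}) = q^{-n/8} \cdot \hat{A}\Bigl(M, \bigotimes_{j \textrm{ odd}}\Lambda_{-q^j} T_{\C}M \otimes \bigotimes_{j \textrm{ even}} S_{q^j} T_{\C}M\Bigr), $$
where $j$ runs over the positive integers. Dessai \cite[\textit{Question 20}]{Des07} proposed that the following coefficients detect sectional curvature.

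\begin{que}
Does every closed Spin manifold of positive sectional curvature have constant elliptic genus?
\end{que}

Equivalently, one asks whether the first $\lceil n/8\rceil$ coefficients vanish. The same problem for nonnegative curvature is discussed in \cite{HW14}.

The main evidence comes from torus actions. Dessai \cite{Des05,Des07} obtained a number of vanishing coefficients which is proportional to the symmetry rank. Weisskopf \cite{Wei13} showed that symmetry rank greater than $\log_2 n-1$ forces either $4$--periodic rational cohomology or the vanishing of the first $\lfloor n/16\rfloor+1$ coefficients. These arguments take place on fixed point sets and say nothing about a metric without isometries. In another direction, Bettiol and Goodman \cite{BG22} proved vanishing theorems for twisted $\hat A$--genera by the Bochner technique. They need no symmetry, but their hypotheses are inequalities between the eigenvalues of the curvature operator.

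In this paper we show that nonnegative \emph{sectional} curvature forces the vanishing of a number of coefficients which grows like a power of the dimension. In place of symmetry we assume only that no single direction carries too much of the scalar curvature. By a \emph{tensor bundle of degree at most $r$} we mean a virtual bundle associated to an integral combination of subrepresentations of the $\mathrm{SO}(n)$--modules $(\C^n)^{\otimes j}$, $j\le r$.

\begin{thm}\label{thmA}
For every $\eps>0$ there is a constant $C_\eps$ with the following property. Let $(M^n,g)$ be a closed Spin manifold with $\sec\ge0$, and let $r\geq 1$ be an integer such that
$$ \min_M \scal \;\ge\; C_\eps\, r\, n^{7/8+\eps}\, \max_{|v|=1}\Ric(v,v). $$
Then $\hat A(M,W)=0$ for every tensor bundle $W$ of degree at most $r$. In particular, the first $r+1$ coefficients of $\phi_0(M)$ and of the Witten genus vanish.
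\end{thm}

For an Einstein metric the scalar curvature is $n$ times the Ricci curvature. For fixed $r$, the theorem therefore tolerates a deviation from the Einstein condition by a factor which tends to infinity with $n$. If the deviation is bounded, we obtain the following.

\begin{cor}\label{corA}
Let $\alpha<\frac18$ and $\theta>0$, and let $n\ge n_0(\alpha,\theta)$. Let $(M^n,g)$ be a closed Spin manifold with $\sec\ge0$ and $\theta\Lambda\le\Ric\le\Lambda$ for some constant $\Lambda$; for instance, let $g$ be Einstein with $\sec\geq0$. Then the first $\lfloor n^\alpha\rfloor+1$ coefficients of $\phi_0(M)$ vanish.
\end{cor}

The algebraic part of the proof gives a better exponent if the sectional curvature itself is pinched. The pinching constant is allowed to be small.

\begin{thm}\label{thmB}
For every $\eps>0$ there is a constant $c_\eps>0$ with the following property. Let $(M^n,g)$ be a closed Spin manifold with $0<\delta K\le\sec\le K$ for a constant $\delta$ and a function $K$. Then $\hat A(M,W)=0$ for every tensor bundle $W$ of degree at most $c_\eps\,\delta\, n^{1/2-\eps}$.
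\end{thm}

Thus, for any given pinching constant, each coefficient of the elliptic genus vanishes in all sufficiently large dimensions. Our last result shows that both curvature hypotheses in Theorem \ref{thmA} are needed, and that $n^{1/8-\eps}$ cannot be replaced by $\sqrt n$.

\begin{thm}\label{thmC}
There are closed Spin manifolds $M^n$ of arbitrarily large dimension of each of the following kinds.
\begin{enumerate}[1.)]
\item $M$ is Einstein with $\scal>0$, and $\hat A(M,T_\C M)\neq0$.
\item $M$ has $\sec\ge0$, and $\hat A(M,W)\ne0$ for a tensor bundle of degree at most $2$.
\item $M$ has $\sec\ge0$ and $\min\scal\ge c\,n\max\Ric>0$ for an absolute constant $c>0$, and $\hat A(M,W)\ne0$ for a tensor bundle of degree at most $\sqrt n$.
\end{enumerate}
\end{thm}

The manifolds in the first part are Fermat hypersurfaces, whose use for this purpose is well known (compare \cite{HS18}). By Corollary \ref{corA}, in large dimensions they admit Einstein metrics of positive Ricci curvature, but no Ricci-pinched metric of nonnegative sectional curvature.

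We do not answer Dessai's question in full: the hypothesis on the Ricci curvature remains, and we reach fewer than $n/8$ coefficients. The manifolds in the last two parts of Theorem \ref{thmC} are $\CP^3$--bundles, whose elliptic genus is zero \cite{Och87}. They show that a complete answer has to use cancellations which are special to the elliptic genus.

Let us outline the proof of Theorem \ref{thmA}. Normalize the metric by $\Ric\le1$, so that the scalar curvature is at most $n$. A pointwise Bochner argument cannot succeed. If $J$ is a complex structure on $\R^n$, the algebraic curvature tensor with $\sec(X,Y)=\langle JX,Y\rangle^2$ has $\Ric=1$. Yet its curvature operator has an eigenvalue of order $n$, and each tangent factor of the twisting bundle contributes a term of order $n$ to the Weitzenb\"ock formula. We show that such tensors cannot occur on the bulk of a closed manifold.

Let $\mu$ be the norm of the curvature operator. First, nonnegative sectional curvature and a Clifford algebra estimate bound the contribution of each tangent factor by roughly $\sqrt{n(1+\mu)}$. Next, we run the Ricci flow for a time of order $1/n$. The second Bianchi identity then shows that the eigenforms belonging to large eigenvalues of the curvature operator vary slowly. But the Bochner formula for two-forms forbids slowly varying eigenforms with large eigenvalues. This yields a Hardy inequality, which says that $\mu$ is at most about $n^{3/4}$ on average with respect to any spinor of moderate energy. Each tangent factor then costs about $n^{7/8}$.

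Section 2 fixes the conventions and recalls the formulas we use. Section 3 contains the algebraic estimates. In Section 4 we prove the two analytic propositions and deduce the theorems.

\section{Geometric and topological background}

All manifolds are closed and smooth, of dimension $n\ge4$. The dependence of constants on $n$ is the main issue of this paper.

\begin{nota}
We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. A subscript, as in $\lesssim_\eps$, names a parameter on which $C$ may depend. Constants never depend on $n$. Components refer to an orthonormal frame, repeated indices are summed, and $|T|^2$ is the sum of the squares of all components of a tensor $T$. Operator norms are denoted by $\|\cdot\|$.
\end{nota}

\subsection{Curvature tensors}
Our signs are such that $R_{1212}$ is a sectional curvature, $\Ric_{ik}=R_{ijkj}$ and $[\nabla_i,\nabla_j]X_k=R_{ijkl}X_l$. An algebraic curvature tensor acts on skew tensors $\alpha$ and on symmetric tensors $\sigma$ by
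$$ (R\alpha)_{ij}=R_{ijkl}\alpha_{kl},\qquad (R^\circ\sigma)_{ik}=R_{ijkl}\sigma_{jl}. $$
The Jacobi operator of a vector $v$ is $J_v=R^\circ(v\otimes v)$. We set
$$ \mu=\mu(R)=\|R\colon\Lambda^2\to\Lambda^2\|,\qquad \rho=\rho(R)=\max_{|u|=1}|R(u,\cdot,\cdot,\cdot)|. $$
Note that $\mu\le|R|\le\sqrt n\,\rho$.

The first Bianchi identity has two consequences which we need. If $N,N'$ are $2$--tensors with symmetric parts $\sigma,\sigma'$ and skew parts $\alpha,\alpha'$, then
\begin{equation}\label{cross}
R_{ijkl}N_{jk}N'_{il}=-\langle R^\circ\sigma,\sigma'\rangle-\tfrac12\langle R\alpha,\alpha'\rangle .
\end{equation}
There are no mixed terms, because the left side is unchanged when both tensors are transposed. Moreover, the tensor $T=R(u,\cdot,\cdot,\cdot)$ satisfies
\begin{equation}\label{hook}
T_{jkl}T_{kjl}=\tfrac12|T|^2 .
\end{equation}

\subsection{Elliptic genus}
We refer to \cite{HBJ92} for the elliptic genus and the Witten genus. All we use is that the coefficient of $q^j$ in $q^{n/8}\phi_0(M)$, and likewise in the Witten genus, equals $\hat A(M,W_j)$ for a tensor bundle $W_j$ of degree at most $j$. This is clear from the product expansions.

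Let $M$ be Spin with spinor bundle $S$. By the Index Theorem, $\hat A(M,W)$ is the index of the Dirac operator twisted by $W$. Hence all these numbers vanish in degrees at most $r$ as soon as, for \emph{some} metric, the Dirac operator $D$ on $S\otimes TM^{\otimes j}$ is injective for all $j\le r$.

Let $e_i$ act by Clifford multiplication, so that $e_ie_j+e_je_i=-2\delta_{ij}$. Let $R_{ij}$ be the skew matrix $(R_{ijkl})_{k,l}$, and consider the self-adjoint endomorphism
$$ H=\sum_{i,j}e_ie_j\otimes R_{ij} $$
of $S\otimes TM$. By \cite[\textit{Theorem II.8.17}]{LM89}, $D^2$ is the sum of $\nabla^*\nabla+\frac14\scal$ and of one copy of $\frac12H$ for each tangent factor. So if $D\psi=0$ and $j\le r$, then
\begin{equation}\label{weitz}
\int_M|\nabla\psi|^2+\frac{\scal}{4}|\psi|^2\;\le\;\frac r2\int_M\|H\|\,|\psi|^2 .
\end{equation}

\subsection{Ricci flow}
The Ricci flow $\partial_tg=-2\Ric$ exists as long as the curvature stays bounded, and it preserves lower bounds for the scalar curvature. Let $D_t$ be the time derivative in evolving orthonormal frames. Then $(D_t-\Delta)R=Q$, where
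\begin{equation}\label{Q}
Q_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq},
\end{equation}
and $(D_t-\Delta)\Ric=2R^\circ(\Ric)$; see \cite[\textit{Chapter 2}]{Bre10}. Hamilton's commutation formula \cite[\textit{Section 2}]{Ham93} gives
\begin{equation}\label{comm}
\begin{split}
(D_t-\Delta)\nabla_mR_{ijkl}=\nabla_mQ_{ijkl}&+2R_{mpiq}\nabla_pR_{qjkl}+2R_{mpjq}\nabla_pR_{iqkl}\\
&+2R_{mpkq}\nabla_pR_{ijql}+2R_{mplq}\nabla_pR_{ijkq}.
\end{split}
\end{equation}

We apply the maximum principle to quantities which depend on a point and on an auxiliary unit tensor or frame $\zeta$. At a maximum we extend $\zeta$ by parallel transport, so that $\nabla\zeta$, $\Delta\zeta$ and $D_t\zeta$ vanish there. An upper bound for $\partial_t-\Delta$ at this point bounds the Dini derivative of the maximum.

\section{Elementary estimates}

\subsection{Gaussian averages}
Nonnegative sectional curvature means that all Jacobi operators are nonnegative. We exploit this by averaging. The first two parts of the next lemma are of a classical type (compare \cite{BK78}). The third is the one which controls the Dirac operator.

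\begin{lem}\label{gauss}
Let $R$ be an algebraic curvature tensor with $\sec\ge0$ and $\Ric\le1$. Then
\begin{enumerate}[1.)]
\item $\|R^\circ\|\le1$,
\item $\langle R\alpha,\alpha\rangle\ge-\frac23|\alpha|^2$ for all skew $\alpha$,
\item $\rho^2\le2(1+\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
\textit{Ad 1.} In an eigenbasis of $\sigma$ we have
$$ |\langle R^\circ\sigma,\sigma\rangle|=\Bigl|\sum_{i,j}R_{ijij}\sigma_i\sigma_j\Bigr|\le\sum_{i,j}R_{ijij}\sigma_i^2\le|\sigma|^2 . $$

\textit{Ad 2.} Let $v$ be a standard Gaussian vector. Let $Y=Y(v)\in\R^n$ be a polynomial of degree at most two with $\E Y=0$, and let $\sigma,\alpha$ be the symmetric and skew parts of $N_{ij}=\partial_jY_i$. Integration by parts gives $\E[v_jv_lF]=\delta_{jl}\E F+\E[\partial_j\partial_lF]$. We apply this to $F=Y_iY_k$. Since the second derivatives of $Y$ are constant and $\E Y=0$, we get
$$ \E\langle J_vY,Y\rangle=\E\Ric(Y,Y)+\E\,R_{ijkl}(N_{ij}N_{kl}+N_{kj}N_{il}). $$
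By \eqref{cross}, this reads
\begin{equation}\label{avg}
\E\langle J_vY,Y\rangle=\E\Bigl[\Ric(Y,Y)+\tfrac32\langle R\alpha,\alpha\rangle-\langle R^\circ\sigma,\sigma\rangle\Bigr].
\end{equation}
The left side is nonnegative. The choice $Y=\alpha v$ proves the claim.

\textit{Ad 3.} Fix a unit vector $u$ and put $Y=J_vu-\Ric(u)$, that is, $Y_i=R_{ijkl}u_k(v_jv_l-\delta_{jl})$. By \eqref{hook},
$$ \E|Y|^2=\tfrac32|R(u,\cdot,\cdot,\cdot)|^2,\qquad \E|N|^2=2\,\E|Y|^2 . $$
Hence \eqref{avg} and the first part give $\E\langle J_vY,Y\rangle\le3(1+\mu)\E|Y|^2$. Since $J_v\ge0$, the Cauchy--Schwarz inequality yields
$$ \bigl(\E|Y|^2\bigr)^2=\bigl(\E\langle J_vu,Y\rangle\bigr)^2\le\E\langle J_vu,u\rangle\cdot\E\langle J_vY,Y\rangle\le3(1+\mu)\,\E|Y|^2 . $$
So $\E|Y|^2\le3(1+\mu)$, as required.
\end{proof}

The Ricci flow does not preserve $\sec\ge0$, so we need a slightly larger class.

\begin{dfn}
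An algebraic curvature tensor is \emph{admissible} if $\sec\ge-\frac1n$ and $\Ric\le2$.
\end{dfn}

\begin{lem}\label{adm}
An admissible curvature tensor satisfies $\|R^\circ\|\le4$ and $R\ge-3$ on $\Lambda^2$. Moreover,
$$ \rho^2\lesssim1+\mu,\qquad \mu\le|R|\lesssim n,\qquad \rho^2\lesssim n . $$
\end{lem}

\begin{proof}
Let $R^1$ be the tensor of constant curvature one. Then $\|(R^1)^\circ\|=n-1$, $R^1=2$ on $\Lambda^2$ and $\rho(R^1)^2=2(n-1)$. Lemma \ref{gauss} applies to $\frac13(R+\frac1nR^1)$ and gives the first three claims. Next, $|R|^2\le n\rho^2\lesssim n(1+|R|)$, which implies the remaining ones.
\end{proof}

\subsection{Clifford algebras}
For a real tensor $T$ of order $d$ we write $T(e)=T_{i_1\ldots i_d}e_{i_1}\cdots e_{i_d}$. The triangle inequality gives $\|T(e)\|\le n^{d/2}|T|$, and anticommutativity halves the exponent. This is known in the theory of fermionic systems (see \cite{ACKK24}). We include a short proof.

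\begin{lem}\label{scalar}
We have $\|T(e)\|\lesssim_d n^{\lfloor d/2\rfloor/2}\,|T|$.
\end{lem}

\begin{proof}
Let $c_d$ be the smallest constant with $\|T(e)\|\le c_d|T|$ for all $T$ of order $d$. Then $c_0=1$. Splitting off the first index shows that $c_d\le\sqrt n\,c_{d-1}$. It therefore suffices to prove $c_d\lesssim_d\max_{k<d}c_k$ for odd $d$.

For odd $d$ the adjoint of $T(e)$ is $-T'(e)$, where $T'$ is obtained by reversing the order of the indices. In the product $T'(e)T(e)$ we move all factors of $T(e)$ to the left, using $e_ie_j=-e_je_i-2\delta_{ij}$. We obtain one term for each partial matching between the slots of $T'$ and those of $T$. The empty matching contributes $-T(e)T'(e)$, since $d^2$ is odd. A matching with $k\ge1$ pairs contributes
$$ \pm2^k\sum_K T_K(e)\,T'_K(e), $$
where $T_K$ and $T'_K$ are the tensors of order $d-k$ obtained by inserting the multi-index $K$ into the matched slots. The norm of this term is at most $2^kc_{d-k}^2\sum_K|T_K||T'_K|\le2^kc_{d-k}^2|T|^2$. Hence
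$$ \|T(e)\|^2\le\|T(e)^*T(e)+T(e)T(e)^*\|\lesssim_d\max_{k<d}c_k^2\,|T|^2 . \qedhere $$
\end{proof}

The coefficients of $H$ are matrices of size $n$. Passing to a high power makes this size harmless.

\begin{lem}\label{cliff}
For every algebraic curvature tensor and every $\eps>0$ we have $\|H\|\lesssim_\eps n^{1/2+\eps}\rho$.
\end{lem}

\begin{proof}
We view $H^k$ as an $n\times n$ matrix with entries in the Clifford algebra. Its $(a,b)$ entry is $T^{ab}(e)$, where
$$ T^{ab}_{i_1j_1\ldots i_kj_k}=(R_{i_1j_1}\cdots R_{i_kj_k})_{ab}. $$
By the definition of $\rho$ we have $\sum_{i,j}R_{ij}^*R_{ij}\le\rho^2$. Applying this $k$ times gives $\sum_{a,b}|T^{ab}|^2\le n\rho^{2k}$. Since $H$ is self-adjoint, Lemma \ref{scalar} yields
$$ \|H\|^{2k}=\|H^k\|^2\le\sum_{a,b}\|T^{ab}(e)\|^2\lesssim_k n^{k+1}\rho^{2k}. $$
We choose $k\ge1/(2\eps)$.
\end{proof}

\section{Proofs of the results}

\subsection{Smoothing the metric}
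It is a familiar idea that a short Ricci flow regularizes a metric and almost preserves its curvature bounds \cite{BMR84,Shi89,Ron96}. What matters here is the dependence on $n$. The usual derivative estimate gives $|\nabla R|\lesssim n^{3/2}$. We gain a factor $\sqrt n$ when $\nabla R$ is applied to a two-form.

\begin{prop}\label{smooth}
Suppose that $(M^n,g)$ satisfies $\sec\ge0$, $\Ric\le1$ and $\scal\ge s$. Then $M$ carries a metric with admissible curvature tensor and $\scal\ge s$, such that all two-forms $\omega$ satisfy
\begin{equation}\label{slow}
\sum_m|(\nabla_mR)\omega|^2\lesssim n^2|\omega|^2 .
\end{equation}
\end{prop}

\begin{proof}
We run the Ricci flow from $g$ up to the time $t_0=1/(128n)$. The bound $\scal\ge s$ is preserved.

\textit{Step 1. The flow exists on $[0,t_0]$ and stays admissible.} As long as $R$ is admissible, we have $\|\Ric\|\le2$, and $J_v$ has trace norm at most $4|v|^2$. Hence $2\langle R^\circ(\Ric)v,v\rangle=2\operatorname{tr}(J_v\Ric)\le16$ for unit vectors $v$. The symmetric part of $N_{pq}=R_{1p2q}$ is $\frac14(J_{e_1+e_2}-J_{e_1-e_2})$, which has norm at most $4$. By \eqref{Q},
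$$ Q_{1212}=\sum_{p,q}R_{12pq}^2+2\langle J_{e_1},J_{e_2}\rangle-2N_{pq}N_{qp}\ge-64 . $$
The maximum principle gives $\sec\ge-64t$ and $\Ric\le1+16t$. For $t\le t_0$ these bounds are strictly stronger than admissibility. Since admissible tensors are bounded, the claim follows by continuity. From now on we use $|R|\lesssim n$ and $\rho^2\lesssim n$, as provided by Lemma \ref{adm}.

\textit{Step 2. We have $t|\nabla R|^2\lesssim n^2$.} Put $P=\nabla R$ and $E=(D_t-\Delta)P$. By \eqref{Q} and \eqref{comm}, $E$ is a sum of a bounded number of terms. In each of them two indices of $R$ are contracted with two indices of $P$. Hence $|E|\lesssim|R||P|\lesssim n|P|$, and similarly $|Q|\lesssim n^2$. Therefore
$$ (\partial_t-\Delta)\bigl(t|P|^2+|R|^2\bigr)\le|P|^2+2t|P||E|-2|P|^2+2|R||Q|\lesssim nt|P|^2+n^3 . $$
Since $nt_0\le1$, the maximum principle gives $t|P|^2+|R|^2\lesssim n^2$.

\textit{Step 3. A finer derivative estimate.} For a $3$--tensor $\zeta$ we put
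$$ F(\zeta)_i=R_{ijkl}\zeta_{jkl},\qquad G(\zeta)_{mi}=\nabla_mR_{ijkl}\,\zeta_{jkl},\qquad \gamma=\max_{|\zeta|=1}|G(\zeta)| . $$
We define $Q(\zeta)$ and $E(\zeta)$ in the same way as $F(\zeta)$ and $G(\zeta)$. Let $|\zeta|=1$. Then $|F(\zeta)|\le\rho\lesssim\sqrt n$, and \eqref{Q} gives $|Q(\zeta)|\le5\rho|R|\lesssim n^{3/2}$. We claim that
\begin{equation}\label{error}
|E(\zeta)|\lesssim n\gamma+\sqrt n\,|P| .
\end{equation}
To see this, we pair $E(\zeta)_{mi}$ with a unit tensor $\eta_{mi}$. We sort the terms of $E$ by the position of the indices $m$ and $i$.

\begin{itemize}
\item Both indices lie on $P$. Then the term comes from $\nabla_mQ$, and $m$ is the derivative index. By the symmetries of $R$, the term is a multiple of $\langle\eta,G(\zeta')\rangle$, where $\zeta'$ is a contraction of $R$ with $\zeta$. As $|\zeta'|\le|R|$, it is $\lesssim n\gamma$.
\item Exactly one of them lies on $R$. Then $R$ shares one index with $\eta$, one with $\zeta$ and two with $P$. Inserting vectors $u,w$ into any two slots of $R$ gives a tensor of norm at most $\rho|u||w|$. So the contraction of $R$ with $\eta$ and $\zeta$ has norm at most $\rho$, and the term is $\lesssim\sqrt n\,|P|$.
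\item Both indices lie on $R$. The only such term is $2\eta_{mi}R_{mpiq}G(\zeta)_{pq}$, which is $\lesssim n\gamma$.
\end{itemize}
This proves \eqref{error}.

Let $\Phi(t)$ be the maximum of $t|G(\zeta)|^2+|F(\zeta)|^2$ over all points of $M$ and all unit tensors $\zeta$. Then $t\gamma^2\le\Phi$ everywhere. At a maximum we have $\nabla(F(\zeta))=G(\zeta)$. Using \eqref{error} and Step 2, we find
\begin{align*}
(\partial_t-\Delta)\bigl(t|G(\zeta)|^2+|F(\zeta)|^2\bigr)&\le-|G(\zeta)|^2+2t\gamma|E(\zeta)|+2|F(\zeta)||Q(\zeta)|\\
&\lesssim n\Phi+n^{3/2}\sqrt\Phi+n^2\\
&\lesssim n\Phi+n^2 .
\end{align*}
Since $\Phi(0)\lesssim n$ and $nt_0\le1$, it follows that $\Phi(t_0)\lesssim n$. Thus $\gamma^2\lesssim n^2$ at time $t_0$.

\textit{Step 4. Conclusion.} By the second Bianchi identity, a two-form $\omega$ satisfies
$$ \omega_{ij}\nabla_mR_{ijkl}=-2\,\omega_{ij}\nabla_iR_{jmkl}. $$
Pairing this with a unit tensor $\zeta_{mkl}$ gives $-2\langle\omega,G(\zeta)\rangle$. Hence the left side of \eqref{slow} is at most $4\gamma^2|\omega|^2$, and the metric at time $t_0$ has all the required properties.
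\end{proof}

\subsection{A Hardy inequality for the curvature operator}
For an admissible tensor, $\mu$ can be of order $n$. The next proposition shows that a function has to pay a large amount of energy in order to concentrate where this happens.

\begin{prop}\label{hardy}
Let $(M^n,g)$ have an admissible curvature tensor which satisfies \eqref{slow}. Let $f$ be a Lipschitz function with $\int f^2=1$ and $\int|\nabla f|^2\le I$. Then
$$ \int_M\mu f^2\lesssim\sqrt n\,(n+I)^{1/4}\log n . $$
\end{prop}

\begin{proof}
We apply the Bochner formula for two-forms to a smooth substitute for the projection onto the top eigenspace of $R$.

Let $p=\lceil\log_2n\rceil$, and let $\tau\ge1$ be a constant to be chosen later. We consider the smooth endomorphisms
$$ A=(R/\tau)^p,\qquad B=\frac{A}{\sqrt{1+|A|^2}} $$
of $\Lambda^2$, and regard them as $4$--tensors. Note that $|B|\le1$. At a given point, let $\omega_c$ be an orthonormal basis of eigenforms of $R$ with eigenvalues $\lambda_c$, and put $x_c=\lambda_c/\tau$. Then $|A|^2=\sum x_c^{2p}$. There are at most $n^2$ eigenvalues, and $n^{1/p}\le2$. So H\"older's inequality gives
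\begin{equation}\label{holder}
\sum_c x_c^{2p-2}\le4(1+|A|^2),\qquad \sum_c|x_c|^{2p+1}\ge\tfrac12|A|^2\max_c|x_c| .
\end{equation}

\textit{Step 1. Three properties of $B$.} We claim that, for unit vectors $u$,
\begin{equation}\label{B}
|\nabla B|\lesssim\frac{pn}{\tau},\qquad |B(u,\cdot,\cdot,\cdot)|^2\lesssim\frac{n}{\tau^2},\qquad \langle RB,B\rangle\ge\frac{\mu-\tau}{4}-6 .
\end{equation}
The $(c,d)$ entry of $\nabla_mA$ is $\tau^{-1}\langle(\nabla_mR)\omega_c,\omega_d\rangle\sum_{k=0}^{p-1}x_c^kx_d^{p-1-k}$. Hence \eqref{slow} and \eqref{holder} imply
$$ |\nabla A|^2\le\frac{2p^2}{\tau^2}\sum_cx_c^{2p-2}\sum_m|(\nabla_mR)\omega_c|^2\lesssim\frac{p^2n^2}{\tau^2}(1+|A|^2). $$
Since $|\nabla B|\le|\nabla A|/\sqrt{1+|A|^2}$, the first claim follows. The second follows from $\rho^2\lesssim n$ and
$$ |A(u,\cdot,\cdot,\cdot)|^2=\sum_cx_c^{2p}|\omega_c(u,\cdot)|^2\le\frac{1+|A|^2}{\tau^2}\sum_c\lambda_c^2|\omega_c(u,\cdot)|^2\le\frac{1+|A|^2}{\tau^2}\,\rho^2 . $$
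For the third, Lemma \ref{adm} gives $\lambda_c\ge|\lambda_c|-6$. By \eqref{holder},
$$ \langle RB,B\rangle=\frac{\sum_c\lambda_cx_c^{2p}}{1+|A|^2}\ge\frac\mu2\cdot\frac{|A|^2}{1+|A|^2}-6 . $$
If $\mu\ge\tau$, then $|A|\ge1$ and the right side is at least $\frac\mu4-6$. Otherwise it is at least $-6$. This proves \eqref{B}.

\textit{Step 2. The Bochner formula.} Put $(\delta B)_{kab}=\nabla_jB_{jkab}$ and
$$ Z_i=B_{jkab}\nabla_jB_{ikab}-B_{ikab}(\delta B)_{kab}. $$
Then
$$ \operatorname{div}Z=\nabla_iB_{jkab}\nabla_jB_{ikab}-|\delta B|^2+B_{jkab}[\nabla_i,\nabla_j]B_{ikab}. $$
The commutator produces one term for each slot of $B$:
$$ \Ric_{jl}B_{jkab}B_{lkab}+R_{ijkl}B_{jkab}B_{ilab}+R_{ijal}B_{jkab}B_{iklb}+R_{ijbl}B_{jkab}B_{ikal}. $$
The first is at most $2$. By \eqref{cross}, the second equals $-\frac12\langle RB,B\rangle$. The third is the sum over $k$ and $b$ of the expressions \eqref{cross} with $N_{ja}=N'_{ja}=B_{jkab}$. Since $\|R^\circ\|\le4$ and $R\ge-3$, it is at most $4$. The same holds for the fourth. Altogether,
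$$ \tfrac12\langle RB,B\rangle\le|\nabla B|^2-|\delta B|^2+10-\operatorname{div}Z . $$

\textit{Step 3. Integration.} We multiply by $f^2$ and integrate by parts. The divergence turns into $2f\langle\nabla f,Z\rangle$, and
$$ 2f\langle\nabla f,Z\rangle\le2|f||\nabla f||\nabla B|+f^2|\delta B|^2+|B(\nabla f,\cdot,\cdot,\cdot)|^2 . $$
The terms with $\delta B$ cancel. Inserting \eqref{B}, we arrive at
$$ \int_M\mu f^2\lesssim\tau+\frac{p^2n^2}{\tau^2}+\frac{pn}{\tau}\sqrt I+\frac{nI}{\tau^2}. $$
If $n+I\le n^2$, we choose $\tau=p\sqrt n\,(n+I)^{1/4}$. Each of the four terms is then at most $\tau$, which proves the proposition in this case. If $n+I>n^2$, the assertion follows from $\mu\lesssim n$.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}

\begin{proof}[Proof of Theorem \ref{thmA}]
If the Ricci tensor vanishes, then $M$ is flat and all its Pontryagin numbers are zero. Otherwise we scale $g$ so that $\max\Ric=1$, and we put $s=\min\scal$. Then $0<s\le n$. We replace $g$ by the metric of Proposition \ref{smooth}.

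Suppose that $\psi$ is a section of $S\otimes TM^{\otimes j}$ with $j\le r$, $D\psi=0$ and $\int|\psi|^2=1$. Put $I=\int|\nabla\psi|^2$. By Kato's inequality, Proposition \ref{hardy} applies to $f=|\psi|$. Lemmas \ref{adm} and \ref{cliff} give $\|H\|\lesssim_\eps n^{1/2+\eps/2}(1+\mu)^{1/2}$. Inserting this into \eqref{weitz}, we obtain
\begin{align*}
I+\frac s4&\lesssim_\eps r\,n^{1/2+\eps/2}\Bigl(\int_M(1+\mu)|\psi|^2\Bigr)^{1/2}\\
&\lesssim_\eps r\,n^{3/4+\eps}(n+I)^{1/8}\\
&\le r\,n^{7/8+\eps}\Bigl(1+\frac In\Bigr).
\end{align*}
Let $C_\eps$ be eight times the resulting constant. The hypothesis $s\ge C_\eps rn^{7/8+\eps}$ then gives
$$ I+\frac s4\le\frac s8\Bigl(1+\frac In\Bigr)\le\frac s8+\frac I8, $$
which is impossible. Hence $D$ is injective on $S\otimes TM^{\otimes j}$ for all $j\le r$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
We have $\min\scal\ge\theta n\max\Ric$. Choose $\eps>0$ with $\alpha+\eps<\frac18$. For large $n$, Theorem \ref{thmA} applies with $r=\lceil n^\alpha\rceil$.
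\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix a point and normalize $K=1$ there. By polarization, $R$ is bounded on quadruples of unit vectors by an absolute constant. Writing a two-form in normal form $\omega=\sum_ia_i\,e_{2i-1}\wedge e_{2i}$, we see that
$$ |\langle R\omega,\omega\rangle|\lesssim\Bigl(\sum_i|a_i|\Bigr)^2\lesssim n|\omega|^2 . $$
Thus $\mu(R/n)\lesssim1$. Lemma \ref{gauss} applies to $R/n$ and gives $\rho(R)\lesssim n$. By Lemma \ref{cliff} we have $\|H\|\lesssim_\eps n^{3/2+\eps}$, whereas $\scal\ge\delta n(n-1)$. If $r\le c_\eps\delta n^{1/2-\eps}$ and $c_\eps$ is small, then $\frac r2\|H\|<\frac14\scal$ at every point. By \eqref{weitz}, the operators $D$ are injective.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

\begin{proof}
\textit{Ad 1.} Let $N\ge4$ be even and let $M\subset\CP^{N+1}$ be the Fermat hypersurface of degree $N$. Its canonical bundle is $\mathcal O(-2)$, so $M$ is Spin. By \cite{Tia87} it carries a K\"ahler--Einstein metric of positive scalar curvature. In $K$--theory the holomorphic tangent bundle is $T=(N+2)\mathcal O(1)-\mathcal O-\mathcal O(N)$. The Riemann--Roch Theorem gives
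$$ \hat A(M,T_\C M)=2\chi\bigl(M,T(-1)\bigr)=2\Bigl(N+2-\binom{2N}{N+1}\Bigr)\neq0 . $$

\textit{Ad 2. and 3.} Let $N$ be odd and let $k\geq2$ be even. We consider
$$ M=(S^{2N+1}\times\CP^3)/S^1, $$
where $z\in S^1$ acts on the sphere by scalar multiplication and on $\CP^3$ by multiplying the last coordinate with $z^k$. This is the projectivization of $\mathcal O^3\oplus\mathcal O(\pm k)$ over $\CP^N$. Its first Chern class is even, so $M$ is a Spin manifold of dimension $n=2N+6$. The quotient of a standard product metric has $\sec\ge0$.

The Adams operation $W=\Psi^r(T_\C M)$ is a tensor bundle of degree at most $r$. We claim that $\hat A(M,W)\ne0$ if $r\ge2$ and
\begin{equation}\label{range}
k\bigl(r-\tfrac32\bigr)\le\tfrac{N-1}2<k\bigl(r-\tfrac12\bigr).
\end{equation}

Let the circle act on $\CP^3$ with weight one on the last coordinate, and let $\xi(u)$ be the equivariant index of the Dirac operator twisted by $\Psi^r(T_\C\CP^3)$, evaluated at $e^u$. The fixed point set consists of $\CP^2$ and a point. For a suitable generator $x$ of $H^2(\CP^2)$, the fixed point formula reads
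$$ \xi(u)=\pm\int_{\CP^2}\hat A(\CP^2)\,\frac{2\cosh r(x+u)+\ch\Psi^r(T_\C\CP^2)}{2\sinh\frac{x+u}2}\;\pm\;\frac{6\cosh ru}{(2\sinh\frac u2)^3}. $$
Thus $\xi$ is odd, and it is a finite sum $\sum_jc_je^{ju}$ over $j\in\frac12+\mathbb Z$. Recall that for the standard generator $h$ we have
\begin{equation}\label{binom}
\int_{\CP^N}\hat A(\CP^N)\,e^{yh}=\binom{y+\frac{N-1}2}{N}.
\end{equation}
Letting $u\to\infty$, we find that $c_j=0$ for $j>r-\frac12$ and $c_{r-1/2}=\pm\binom r2$.

We now integrate over the fibre of $M\to\CP^N$. The horizontal summand of $W$ contributes nothing, because the equivariant $\hat A$--genus of $\CP^3$ vanishes. Hence
$$ \hat A(M,W)=\pm\sum_jc_j\int_{\CP^N}\hat A(\CP^N)\,e^{jkh}. $$
For odd $N$ the polynomial \eqref{binom} is odd in $y$, and its zeros are the integers with $|y|\le\frac{N-1}2$. By \eqref{range}, only $j=\pm(r-\frac12)$ contribute, and their contributions are equal and nonzero. This proves the claim.

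The choice $k=N-1$ and $r=2$ proves the second part. For the third we take $N=k^2+1$ and $r=\frac k2+1$. Then \eqref{range} holds and $r\le\sqrt n$. We give the sphere the radius $\sqrt N$ and scale the Fubini--Study metric so that the product has $\Ric=2$. The Killing field $V$ of the circle action satisfies $|V|^2\ge N$ and $\|\nabla V\|\lesssim k$. By O'Neill's formula, passing to the quotient raises the curvature of an orthonormal horizontal pair $X,Y$ by $3\langle\nabla_XV,Y\rangle^2/|V|^2$. Therefore $M$ satisfies
$$ \Ric\lesssim1+k^2/N\lesssim1,\qquad \scal\ge2(n+1)-4\ge n . $$
This proves the third part.
\end{proof}

\end{document}
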